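\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{conventions}[prop]{Conventions}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}_n}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}

\title[Generic $v_n$-periodic homotopy of the $K(n)$-local sphere]{The generic $v_n$-periodic homotopy of the $K(n)$-local sphere at large primes}
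\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the generic $v_n$-periodic part of the homotopy groups of the $K(n)$-local sphere, in all Adams--Novikov filtrations, for all heights $n\geq 2$ and all primes $p>3n^3$. The answer is the cohomology of the DGA obtained from Ravenel's Lie algebra model for the Morava stabilizer group by deleting $n$ of its $n^2$ generators. It contains the whole mod $p$ cohomology of the strict Morava stabilizer group of height $n-1$, and in large degrees it lifts to the Adams--Novikov $E_2$-term of the sphere. We also show that, for large $n$, the mod $p$ cohomology of the strict Morava stabilizer group of height $n$ has total dimension between $1.21^{n^2}$ and $1.42^{n^2}$. The method is to compare Lubin--Tate space with projective space. In generic degrees, the line bundles are induced modules near the closed point, and a Cartan homotopy contracts their cochains on a punctured neighborhood of it.
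\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{What is calculated in this paper}

Let $\G$ be the extended Morava stabilizer group of height $n$, and let
\[E_*=W(\F_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}],\qquad |u|=2,\]
be the coefficient ring of Morava $E$-theory. Write $I_\ell=(p,u_1,\dots,u_{\ell-1})$, with $I_0=0$, and write $\m=I_n$. When $2p-2>n^2$, the descent spectral sequence \cite{DH04} collapses, and
\begin{equation}\label{descent}
\pi_{t-s}L_{K(n)}S^0\cong H^s(\G;E_t)\qquad\text{for }(2p-2)\mid t\text{ and }0\leq s\leq n^2 .
\end{equation}
The standard plan for calculating these groups has two stages. The first is to calculate $H^*(\G;E_*/\m)$. The second is to run $n$ Bockstein spectral sequences, passing from $E_*/I_{\ell+1}$ to $E_*/I_\ell$ for $\ell=n-1,\dots,0$.

Kang and Salch \cite{KS} carried out the first stage in internal degree zero, at all heights. The second stage has been completed only for $n\leq 2$. Here we carry out the second stage at all heights, in all but a fraction $O(n/p)$ of the internal degrees of its input. We also find how fast that input grows with $n$.

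The answer is expressed in terms of Ravenel's DGA \cite{Ra77,Ra86}
\[
\Lambda_n=\Lambda_{\F_p}(h_{i,j}:1\leq i\leq n,\ j\in\Z/n),\qquad dh_{i,j}=\sum_{0<l<i}h_{l,j}h_{i-l,j+l},
\]
in which $h_{i,j}$ has internal degree $2p^j(p^i-1)$ modulo $2(p^n-1)$. It is the Chevalley--Eilenberg complex of a Lie algebra $L(n,n)$, and at large primes its cohomology is the output of the first stage. For $0\leq \ell\leq n$, define a quotient DGA
\[
\Lambda_n^{(\ell)}=\Lambda_n/(h_{n-i,i}:\ell\leq i\leq n-1).
\]

\begin{definition}\label{def generic}
An even integer $t$ is \emph{generic} if $t/2\not\equiv 0,\pm1,\dots,\pm4n \pmod p$. The \emph{shallow quotient} $\Sh^{s,t}_\ell$ of $H^s(\G;E_t/I_\ell)$ is the image of the reduction map
\[H^s(\G;E_t/I_\ell)\longrightarrow H^s\big(\G;E_t/(I_\ell+(p)+\m^{2n})\big).\]
\end{definition}

In each residue class of even integers modulo $2(p^n-1)$, the generic ones have density $1-(8n+1)/p$. Here is our main result.

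\begin{letteredtheorem}\label{thm A}
Let $n\geq 2$, let $p>3n^3$, let $0\leq \ell\leq n-1$, and let $t$ be generic.
\begin{enumerate}
\item For every $s$ there is an isomorphism
\[
\Sh_\ell^{s,t}\ \cong\ H^{\,s-(n-\ell),\ t+|v_\ell|+\dots+|v_{n-1}|}\big(\Lambda_n^{(\ell)}\big).
\]
\item The Greek letter map from $H^{s-(n-\ell)}\big(\G;E_t/(I_\ell,u_\ell^\infty,\dots,u_{n-1}^\infty)\big)$ to $\Sh^{s,t}_\ell$ is onto. Here $u_0=p$.
\item If $t$ is sufficiently large, then $\Ext^{s,t}_{BP_*BP}(BP_*,BP_*/I_\ell)\to\Sh^{s,t}_\ell$ is onto.
\end{enumerate}
The group $H^s(\G;E_t)$ is an $\F_p$-vector space. Hence, by \eqref{descent}, the right-hand side of \textup{(1)} for $\ell=0$ is a direct summand of $\pi_{t-s}L_{K(n)}S^0$.
\end{letteredtheorem}

In short, each Bockstein spectral sequence deletes one generator from Ravenel's DGA. Proposition \ref{v action} identifies the resulting action of $v_\ell$. The class $1\in H^0(\Lambda_n^{(0)})$ gives the $n$th Greek letter elements, and the other classes fill out filtrations $n$ through $n^2$.

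Proposition \ref{what remains} explains why we call $\Sh_\ell$ the generic part. In the May spectral sequence for $H^*(\G;E_t/I_\ell)$, all other classes involve only those powers $v_n^e$ with $e$ close to a multiple of $p$.

The answer at height $n$ needs only data from height $n-1$.

\begin{letteredtheorem}\label{thm B}
Let $U_{n-1}$ be the standard $(n-1)$-dimensional module over $L(n-1,n-1)$. Then
\[
H^s\big(\Lambda_n^{(0)}\big)\cong\bigoplus_{i=0}^{n-1}H^{s-i}\big(L(n-1,n-1);\textstyle\bigwedge^iU_{n-1}\big).
\]
In particular, $H^*(\Lambda_{n-1})$ is a summand of $H^*(\Lambda_n^{(0)})$.
\end{letteredtheorem}

So the homotopy of the $K(n)$-local sphere contains, periodically, a regraded copy of the entire output of the first stage at height $n-1$. Write $d_n$ for the total dimension of the mod $p$ cohomology of the strict Morava stabilizer group of height $n$. At large primes the low heights look as follows; the middle column is taken from \cite{KS}.
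\[
\begin{array}{lll}
n\quad & d_n\qquad & \dim H^*(\Lambda_n^{(0)})\\
1&2&1\\
2&12&4\\
3&152&40
\end{array}
\]
Salch \cite{Sa16} has announced that $d_4=3440$, and raises there the question of the size of $d_n$ in general. We determine it up to the constant in the exponent.

\begin{letteredtheorem}\label{thm C}
For all sufficiently large $n$ and all primes $p>3n^3$,
\[1.21^{n^2}\leq d_n\leq 1.42^{n^2},\]
and for some $i$ with $0<i<2p^{n+1}$ the group $\pi_iL_{K(n)}S^0$ is an $\F_p$-vector space of dimension at least $1.21^{n^2}$.
\end{letteredtheorem}

We do not calculate all of $\pi_*L_{K(n)}S^0$. The non-generic degrees are not treated, and neither is the kernel of the map to $\Sh_0$. That kernel includes lower-height families and the classes produced by long Bockstein differentials, such as most $\beta_{ap^k/j}$ with $k\geq1$ at height $2$. We also make no claim that the classes in Theorem \ref{thm A}(3) survive the Adams--Novikov spectral sequence of the sphere.

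\subsection{Earlier calculations}

For trivial coefficients, Dotto and Le Hung \cite{DL} extended the theorem of \cite{KS} to all $p>n+1$. For Lubin--Tate coefficients there are structural theorems at all heights: the rational calculation of \cite{BSSW}, the results on chromatic splitting in coheight one of \cite{BMRSSWZ}, and the finite generation theorem of \cite{OAI}. These do not describe the $v_n$-periodic torsion.

Miller, Ravenel and Wilson \cite{MRW} solved the first Bockstein spectral sequence in cohomological degree zero, at all heights. At height $2$ and $p\geq5$, the complete calculation is due to Shimomura and Yabe \cite{SY}; see also \cite{Be}. At height $3$, Nakai \cite{Na} calculated the invariants of $v_3^{-1}BP_*/(p,v_1^\infty,v_2^\infty)$. It is well known that Greek letter elements of generic index can be detected in $H^*(\Lambda_n)$, as in \cite{KaS} at height $3$, so the nontriviality of the bottom class in Theorem \ref{thm A} is not new. We know of no earlier determination of the full families, in all filtrations, at any height $n\geq3$.

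Several of our tools are borrowed. The linearization of the action is due to Devinatz and Hopkins \cite{DH95}, and the comparison with Lie algebra cohomology to Lazard \cite{La} and Ravenel \cite{Ra77}. Lemma \ref{comparison}(2) is a version, with coefficients and an explicit bound, of Salch's collapse theorem \cite{Sa23}. Kang and Salch use the Cartan homotopy of a semisimple element; we use that of a nilpotent element which becomes invertible after localization. The lower bound for $d_n$ is an application of the Euler characteristic method of Deninger and Singhof \cite{DS}.

\subsection{Outline of the proof of Theorem \ref{thm A}}

\begin{itemize}
\item Modulo $(p,\m^p)$, the module $E_t$ is a line bundle on projective space, with a linear action (\S\ref{sec linear}). For small quotients of it, group cohomology agrees with Lie algebra cohomology (\S\ref{sec comparison}).
\item For generic $t$, this line bundle agrees near the closed point with a module induced from a subalgebra of $L(n,n)$. Shapiro's lemma then produces $\Lambda_n^{(\ell)}$ (\S\ref{sec induced}).
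\item It remains to lift these classes from a small quotient to $E_t/I_\ell$ itself, which means ruling out arbitrarily long Bockstein differentials. We show that a thin punctured neighborhood of the closed point has no cohomology in the relevant weight (\S\ref{sec acyclic}). Every class therefore comes from local cohomology, and lifts automatically (\S\ref{sec blowup}).
\item The center of $\G$ handles the last Bockstein spectral sequence (\S\ref{sec integral}).
\end{itemize}

\subsection{Conventions}

\begin{conventions}\leavevmode
\begin{itemize}
\item Throughout, $n\geq2$ and $p>3n^3$. We write $k=\F_{p^n}$ and $|v_i|=2(p^i-1)$.
\item $\mathcal{O}=W(k)\langle\Pi\rangle$ is the endomorphism ring of the Honda formal group. We write $S=1+\Pi\mathcal{O}$ for the strict stabilizer group and $\Sb=\mathcal{O}^\times=S\rtimes k^\times$, so that $\G=\Sb\rtimes\Gal(k/\F_p)$.
\item Group cohomology is continuous. For the semilinear mod $p$ coefficient modules $Q$ used below, Galois descent gives a natural isomorphism
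\[k\otimes_{\F_p}H^*(\G;Q)\cong H^*(\Sb;Q)=H^*(S;Q)^{k^\times}.\]
\end{itemize}
\end{conventions}

\section{A Lie algebra model for the action on Lubin--Tate space}

\subsection{Ravenel's Lie algebra and its weights}

The quotient
\[\mathfrak{a}=\Pi\mathcal{O}/\Pi^{n+1}\mathcal{O}=k\Pi\oplus\dots\oplus k\Pi^n\]
is a graded nilpotent $\F_p$-algebra. The $k$-algebra $L=k\otimes_{\F_p}\mathfrak{a}$ has a basis $x_{i,j}$, for $1\leq i\leq n$ and $j\in\Z/n$, with $x_{i,j}$ in degree $i$. The nonzero products are $x_{i,j}x_{i',i+j}=x_{i+i',j}$ for $i+i'\leq n$. Under the commutator bracket, $L$ is $k\otimes L(n,n)$. Its Chevalley--Eilenberg complex is $k\otimes\Lambda_n$, with $h_{i,j}$ dual to $-x_{i,j}$.

A \emph{weight} is an element $\lambda=\sum\lambda_i\e_i$ of $\Z^n$, with subscripts read modulo $n$. Its \emph{internal degree} is
\[\deg\lambda=2\sum_i\lambda_ip^i\in\Z/2(p^n-1).\]
Give $h_{i,j}$ the weight $\e_{i+j}-\e_j$. The differential preserves weights, and the weight grading refines the internal grading. Every weight of $\Lambda_n$ has all its coordinates in $[-(n-1),n-1]$.

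Call a weight \emph{small} if its coordinates are at most $5n$ in absolute value.

\begin{lemma}\label{small}
Distinct small weights have distinct internal degrees.
\end{lemma}
\begin{proof}
Let $\delta$ be the difference of two small weights of the same internal degree. Then $|\delta_i|\leq10n\leq p-2$. The integer $\sum_{i=0}^{n-1}\delta_ip^i$ is divisible by $p^n-1$ and smaller than $p^n-1$ in absolute value, so it is zero. Reducing repeatedly modulo $p$ gives $\delta=0$.
\end{proof}

\subsection{The action to order $p$}\label{sec linear}

Let $U$ be the $k$-vector space with basis $y_1,\dots,y_n$. Give $y_i$ the weight $\e_i$ and the \emph{height} $n-i$. Let $B=T\ltimes N$ be the stabilizer in $GL(U)$ of the flag $\langle y_1\rangle\subset\langle y_1,y_2\rangle\subset\cdots$, and let $\mathfrak{n}$ be the Lie algebra of $N$. There is a surjection $L\to\mathfrak{n}$ under which $x_{i,j}$ acts as
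\[y_j\,\partial/\partial y_{i+j}\quad\text{if }1\leq j<i+j\leq n,\]
and as zero otherwise. We call $U$ the \emph{standard module}.

We identify $U$ with the mod $p$ covariant Dieudonn\'e module of the Honda formal group, with $y_n$ spanning its Lie algebra quotient. This gives a homomorphism $\Sb\to B(k)$. On $S$ it is the composite $S\to1+\mathfrak{a}\to N(k)$. The subgroup $k^\times$ maps to $T(k)$, and it acts trivially in weight $\lambda$ exactly when $\deg\lambda=0$.

\begin{prop}[cf.\ \cite{DH95}]\label{linear}
There is an $\Sb$-equivariant isomorphism of graded rings
\[
E_*/\big((p)+\m^p\big)\ \cong\ k[y_1,\dots,y_{n-1},y_n^{\pm1}]/(y_1,\dots,y_{n-1})^p ,
\]
with each $y_i$ in degree $-2$. After rescaling $u_i$ by an element of $k^\times$, it sends $u_i$ to $y_i/y_n$.
\end{prop}
\begin{proof}
An ideal whose $p$th power is zero, in an $\F_p$-algebra, has canonical nilpotent divided powers, with $\gamma_i=0$ for $i\geq p$. By the Grothendieck--Messing theorem \cite[V.1.6]{Me}, deformations along such an ideal correspond naturally to lifts of the Hodge filtration. So $\Spec E_0/((p)+\m^p)$ is equivariantly isomorphic to the $(p-1)$st infinitesimal neighborhood of $[0:\dots:0:1]$ in $\Proj k[y_1,\dots,y_n]$. The module $E_2$ of invariant differentials corresponds to the tautological line $\mathcal{O}(-1)$. This gives the isomorphism.

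The standard coordinate $u_i$ is a $k^\times$-eigenvector with the same character as $y_i/y_n$. A monomial $\prod_l(y_l/y_n)^{a_l}$ with $\sum a_l<p$ has this character only if $\sum a_l(p^l-1)\equiv p^i-1$ modulo $p^n-1$. Both sides lie in $[0,p^n-1)$, so they are equal. Reducing modulo $p$ gives $\sum a_l=1$, and then the monomial is $y_i/y_n$.
\end{proof}

From now on we write $u_i$ for $y_i/y_n$.

\subsection{From group cohomology to Lie algebra cohomology}\label{sec comparison}

Choose elements $g_\nu\in S$ such that the $g_\nu-1$ lift a homogeneous $\F_p$-basis of $\mathfrak{a}$. Filter $R=k[[S]]$ by giving each $g_\nu-1$ its degree in $\mathfrak{a}$. Since $p>n+1$, Lazard's theorem \cite[III.2.3.3]{La} says that $\gr R$ is the enveloping algebra $\mathcal{U}(L)$. Hence a complete filtered $R$-module $Q$ with finite-dimensional graded pieces has a May spectral sequence
\begin{equation}\label{may}
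H^*(L;\gr Q)\Longrightarrow H^*(S;Q).
\end{equation}
The same holds for bounded complexes of such modules.

\begin{lemma}\label{comparison}\leavevmode
\begin{enumerate}
\item For a bounded complex $Q$ of finite-dimensional algebraic $B$-modules, there is a $k^\times$-equivariant spectral sequence $H^*(L;Q)\Rightarrow H^*(S;Q)$.
\item Let $Q$ be a finite-dimensional algebraic $B$-module whose heights lie in an interval of length $w$, where $w+n^2(n+1)/2<p$. Then there is a $k^\times$-equivariant isomorphism $H^*(S;Q)\cong H^*(L;Q)$. It is natural for $N$-linear maps between such modules that are homogeneous for the height.
\end{enumerate}
\end{lemma}
\begin{proof}
Filter $Q$ by height. If $g_\nu-1$ has degree $i$, then it raises height by at least $i$, and its leading term is the action of its image in $\mathfrak{n}$. So $\gr Q=Q$ as an $L$-module, and (1) is a case of \eqref{may}.

For (2), we first compare $R$ and $\mathcal{U}(L)$ in filtrations below $p$. For $g\in S$, the logarithm of its image $\bar g\in1+\mathfrak{a}$ is an element of $\mathfrak{a}\subset L$. The terms of the Baker--Campbell--Hausdorff series of degree less than $p$ are $p$-integral. So $g\mapsto\exp(\log\bar g)$ is a homomorphism from $S$ to the units of $\mathcal{U}(L)/\Fil^p$. It induces a filtered algebra map
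\begin{equation}\label{trunc}
R/\Fil^p\longrightarrow\mathcal{U}(L)/\Fil^p
\end{equation}
which is the identity on associated graded algebras, and hence an isomorphism. Since $w<p$, the element $\exp(x)\in N(k)$ acts on $Q$ by the exponential of the action of $x\in\mathfrak{n}$. So \eqref{trunc} is compatible with the two actions on $Q$.

Shift heights so that those of $Q$ lie in $[0,w]$. In the normalized continuous cochain complex $C$ of $R$ with coefficients in $Q$, let $F_aC$ consist of the cochains that lower filtration by at most $a$. This filtration is exhaustive and bounded below, and $\gr_aC$ calculates the corresponding graded piece of $H^*(L;Q)$. By the Chevalley--Eilenberg complex, that piece is zero when $a$ exceeds $d=n^2(n+1)/2$, the sum of the degrees of the $x_{i,j}$. So $F_dC\to C$ is a quasi-isomorphism.

The cochains in $F_dC$ vanish in filtration above $d+w$. As $d+w<p$, the complex $F_dC$ depends only on the filtered algebra $R/\Fil^p$ and its module $Q$. The same statements hold for $\mathcal{U}(L)$, so \eqref{trunc} gives the isomorphism. The construction is equivariant and natural.
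\end{proof}

Part (2) is the only step in the proof of Theorem \ref{thm A}(1) that needs $p$ to be more than linear in $n$.

\section{The Bockstein spectral sequences in generic degrees}

Except in \S\ref{sec integral}, we fix an integer $\ell$ with $1\leq\ell\leq n-1$. We put $r=n-\ell$, and we fix a generic $t=2m$.

\subsection{Near the closed point: an induced module}\label{sec induced}

Let $M$ be the part of $k[y_\ell,\dots,y_{n-1},y_n^{\pm1}]$ of polynomial degree $-m$. It has a basis of monomials $u^ay_n^{-m}$, where $u^a=u_\ell^{a_\ell}\cdots u_{n-1}^{a_{n-1}}$. Call $|a|=\sum a_i$ the \emph{depth} of this monomial. We normalize its weight to be $\sum a_i(\e_i-\e_n)$, omitting the constant $-m\e_n$. For a nonempty set $J\subseteq\{\ell,\dots,n-1\}$, let $M_J$ be obtained by inverting the $u_i$ with $i\in J$.

The Lie algebra $L$ acts on $M$ and $M_J$ by derivations, and it does not lower depth. We write $M[a,b)$ and $M_J[a,b)$ for the subquotients with depth in $[a,b)$. By Proposition \ref{linear},
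\[M[0,c)\cong E_t/(I_\ell+\m^c)\qquad\text{for }c\leq p.\]

The Chevalley--Eilenberg complexes of these modules are graded by weight. A cochain of weight $\lambda$ is $k^\times$-invariant exactly when $\deg\lambda=t$. Looking at the $n$th coordinate of the weight, we see that
\begin{equation}\label{window}
\text{a cochain of weight $\lambda$ has depth in }\big[-\lambda_n-(n-1),\ -\lambda_n+(n-1)\big].
\end{equation}

For $\ell\leq i\leq n-1$, put $\xi_i=x_{n-i,i}$. These elements commute, and
\begin{equation}\label{xi}
\xi_i\cdot u^ay_n^{-m}=-(m+|a|)\,u_iu^ay_n^{-m}.
\end{equation}
The remaining $x_{i,j}$ span a subalgebra $L^{(\ell)}$ which annihilates $y_n^{-m}$. Its Chevalley--Eilenberg complex is $k\otimes\Lambda_n^{(\ell)}$. Put
\[\eta=\sum_{i=\ell}^{n-1}(\e_n-\e_i).\]
This is the weight of the product $\prod_{i=\ell}^{n-1}h_{n-i,i}$, and $\deg\eta=-|v_\ell|-\dots-|v_{n-1}|$.

\begin{lemma}\label{shapiro}
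If $-\lambda_n\leq3n$, then
\[
H^s(L;M)_\lambda=H^s\big(L;M[0,4n)\big)_\lambda\cong k\otimes H^{s-r}\big(\Lambda_n^{(\ell)}\big)_{\lambda-\eta}.
\]
The group on the right is zero unless $\lambda$ is a weight of $\Lambda_n$.
\end{lemma}
\begin{proof}
By \eqref{window}, cochains of weight $\lambda$ have depth less than $4n$. This gives the equality.

Consider the $L$-linear map
\[\mathcal{U}(L)\otimes_{\mathcal{U}(L^{(\ell)})}k\longrightarrow M,\qquad 1\longmapsto y_n^{-m}.\]
The source has the monomials $\xi^a$ as a basis. By \eqref{xi}, $\xi^a$ maps to
\[(-1)^{|a|}\,m(m+1)\cdots(m+|a|-1)\,u^ay_n^{-m}.\]
Since $t$ is generic, the coefficient is nonzero for $|a|\leq4n$. So the map is an isomorphism on cochains of weight $\lambda$.

Both Lie algebras are nilpotent. Poincar\'e duality for $L$, Shapiro's lemma for homology, and Poincar\'e duality for $L^{(\ell)}$ give
\[
H^s\big(L;\mathcal{U}(L)\otimes_{\mathcal{U}(L^{(\ell)})}k\big)\cong H^{s-r}(L^{(\ell)};k)\otimes\textstyle\bigwedge^r(L/L^{(\ell)})^* .
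\]
The last factor has weight $\eta$. Finally, a monomial of $\Lambda_n^{(\ell)}$ times the product of the deleted generators is a monomial of $\Lambda_n$, which proves the last claim.
\end{proof}

\subsection{Away from the closed point: a contracting homotopy}\label{sec acyclic}

\begin{lemma}\label{cartan}
Let $\lambda$ be a weight such that $m+a\not\equiv0\pmod p$ for all $a$ in the interval \eqref{window}. Then $H^*(L;M_J)_\lambda=0$ for every nonempty $J$.
\end{lemma}
\begin{proof}
Choose $i\in J$, and let $C$ be the Chevalley--Eilenberg complex of $M_J$. The Lie derivative along $\xi_i$ is a chain map $\theta\colon C_\lambda\to C_{\lambda+\e_i-\e_n}$. By Cartan's formula $\theta=d\iota_{\xi_i}+\iota_{\xi_i}d$, it induces zero in cohomology.

Write $\theta=\theta_1+\theta_2$, where $\theta_1$ is the action of $\xi_i$ on $M_J$ and $\theta_2$ is its coadjoint action on $k\otimes\Lambda_n$. Since $u_i$ is invertible, \eqref{xi} and the hypothesis show that $\theta_1\colon C_\lambda\to C_{\lambda+\e_i-\e_n}$ is bijective. It raises depth by one, while $\theta_2$ preserves depth. So $\theta_1^{-1}\theta_2$ lowers depth, and it is nilpotent by \eqref{window}.

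Hence $\theta$ is an isomorphism of complexes. As it induces zero in cohomology, $C_\lambda$ is acyclic.
\end{proof}

\subsection{Lifting classes by means of the blow-up}\label{sec blowup}

Let $\tilde X$ be the blow-up of $X=\Spec E_0/I_\ell$ at its closed point, with exceptional divisor $D\cong\mathbb{P}^{r-1}$. Let $\mathcal{L}$ be the pullback of the line bundle $E_t/I_\ell$ to $\tilde X$. For integers $a\leq b$, put
\[
P[a,b)=R\Gamma\big(\tilde X;\mathcal{L}(-aD)/\mathcal{L}(-bD)\big).
\]
This is an object of the derived category of discrete $k[\Sb]$-modules. By the cohomology of line bundles on projective space, for $c>0$ we have:
\begin{itemize}
\item $P[0,c)=E_t/(I_\ell+\m^c)$;
\item $P[-c,0)=Q_c[1-r]$, where $Q_c$ is a submodule, killed by $\m^c$, of the local cohomology module $H^r_\m(E_t/I_\ell)=E_t/(I_\ell,u_\ell^\infty,\dots,u_{n-1}^\infty)$.
\end{itemize}
The exact triangles
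\begin{equation}\label{triangle}
P[0,b)\longrightarrow P[-c,b)\longrightarrow P[-c,0)
\end{equation}
are compatible as $b$ varies. The groups $H^s(\Sb;P[0,b))$ are finite, so their limit is $H^s(\Sb;E_t/I_\ell)$. The connecting maps therefore assemble into a map
\[
\delta\colon H^{s-r}(\Sb;Q_c)\longrightarrow H^s(\Sb;E_t/I_\ell).
\]
It is induced by the canonical map $R\Gamma_\m\to\mathrm{id}$, so up to sign it is the restriction of the Greek letter map to $Q_c$.

\begin{lemma}\label{punctured}
Let $2n-1\leq c\leq2n$. Suppose that there is a small weight $\lambda$ with $\deg\lambda=t$ and $|\lambda_n|\leq n-1$. Then $H^*(\Sb;P[-c,c))=0$.
\end{lemma}
\begin{proof}
We first replace $X$ by its linear model, the completion of $\Proj k[y_\ell,\dots,y_n]$ at $[0:\dots:0:1]$, with the line bundle $\mathcal{O}(-m)$. Lift the isomorphism of Proposition \ref{linear} to an isomorphism of schemes with line bundles. The two actions of any element of $\Sb$ then differ by an automorphism $\sigma$ that is the identity modulo $\m^p$. We have $(\sigma-1)\m^a\subseteq\m^{a+p-1}$, and similarly for the line bundle. So $\sigma$ acts trivially on $\mathcal{L}(cD)/\mathcal{L}(-cD)$, because $2c\leq p-1$.

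Thus $P[-c,c)$ may be calculated in the linear model. There it is the restriction to $\Sb$ of a bounded complex of finite-dimensional algebraic $B$-modules, and Lemma \ref{comparison}(1) applies. The weights in its cohomology have coordinates at most $c$ in absolute value. So all weights of $H^*(L;P[-c,c))$ are small. By Lemma \ref{small}, the $k^\times$-invariants are exactly the part of weight $\lambda$.

The Lie algebra $\mathfrak{n}$ acts by vector fields, and $T$ preserves the standard affine charts of the blow-up. As a weight-graded complex of $L$-modules, $P[-c,c)$ is therefore calculated by the \v Cech complex, whose terms are sums of the modules $M_J[-c,c)$. By \eqref{window}, cochains of weight $\lambda$ have depth in $[-(2n-2),2n-2]$, which is contained in $[-c,c)$. Hence
\[H^*\big(L;M_J[-c,c)\big)_\lambda=H^*(L;M_J)_\lambda .\]
This vanishes by Lemma \ref{cartan}, since $t$ is generic.
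\end{proof}

\begin{prop}\label{main prop}
Let $2n-1\leq c\leq2n$, and let
\[\rho\colon H^s(\Sb;E_t/I_\ell)\to H^s\big(\Sb;E_t/(I_\ell+\m^c)\big)\]
be the reduction map. Then $\rho$ and $\rho\delta$ have the same image, and this image is isomorphic to $k\otimes H^{s-r,\,t-\deg\eta}(\Lambda_n^{(\ell)})$.
\end{prop}
\begin{proof}
All weights in the Chevalley--Eilenberg complex of $M[0,4n)$ are small. So are all weights of $\Lambda_n^{(\ell)}$ after adding $\eta$. If no small weight has internal degree $t$, then the target of $\rho$ is zero by Lemma \ref{comparison}(1), and so is $H^{*,t-\deg\eta}(\Lambda_n^{(\ell)})$.

Otherwise, by Lemma \ref{small}, there is exactly one small weight $\lambda$ of internal degree $t$. Then
\[H^{*,t-\deg\eta}(\Lambda_n^{(\ell)})=H^*(\Lambda_n^{(\ell)})_{\lambda-\eta}.\]

Suppose first that $|\lambda_n|\leq n-1$. By Lemma \ref{punctured} and the triangle \eqref{triangle} with $b=c$, the map $\rho\delta$ is an isomorphism. In particular, $\rho$ is onto. The heights of $M[0,c)$ lie in an interval of length at most $(2n-1)(n-1)$, and
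\[(2n-1)(n-1)+n^2(n+1)/2<3n^3<p.\]
So Lemma \ref{comparison}(2) identifies the target of $\rho$ with $H^s(L;M[0,c))_\lambda$. By \eqref{window} this is $H^s(L;M)_\lambda$, and Lemma \ref{shapiro} finishes this case.

Now suppose that $|\lambda_n|\geq n$. Then $\lambda$ is not a weight of $\Lambda_n$, so $H^*(\Lambda_n^{(\ell)})_{\lambda-\eta}=0$, and we must show that $\rho=0$.
\begin{itemize}
\item If $-\lambda_n>3n$, then $M[0,c)$ has no cochains of weight $\lambda$, by \eqref{window}. So the target of $\rho$ is zero.
\item If $-\lambda_n\leq3n$, then $H^*(L;M[0,4n))_\lambda=0$ by Lemma \ref{shapiro}. So $H^*(\Sb;M[0,4n))=0$ by Lemma \ref{comparison}(1), and $\rho$ factors through this group.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm A} for $\ell\geq1$]
Parts (1) and (2) follow from Proposition \ref{main prop} with $c=2n$, by Galois descent.

For (3), let $Q$ be the subcomodule of $BP_*/(I_\ell,v_\ell^\infty,\dots,v_{n-1}^\infty)$ annihilated by $I_n^{2n}$. It is killed by $p$ and by $I_n^p$, so multiplication by $v_n^p$ is a comodule map on $Q$. Writing $\Ext(-)$ for $\Ext_{BP_*BP}(BP_*,-)$, we get $\Ext(v_n^{-1}Q)$ from $\Ext(Q)$ by inverting $v_n^p$.

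By Morava's change of rings theorem \cite{De},
\[\Ext(v_n^{-1}Q)\cong H^*(\G;E_*\otimes_{BP_*}Q).\]
This is a finitely generated $\F_p[v_n^{\pm p}]$-module, so $\Ext(Q)$ maps onto it in all sufficiently large internal degrees. The module $E_t\otimes_{BP_*}Q$ contains $Q_{2n}$, and the Greek letter maps for $BP_*$ and for $E_*$ are compatible. So (3) follows from the surjectivity of $\rho\delta$ onto the image of $\rho$.
\end{proof}

\subsection{The integral case}\label{sec integral}

\begin{proof}[Proof of Theorem \ref{thm A} for $\ell=0$]
Since $p\nmid n$, the reduced norm splits $\G$ as a product $Z\times\G'$, where $Z=1+p\Z_p$ is central. Let $z=1+p$. For any coefficient module, the cochains of $\G$ are modeled by the fiber of $z-1$ acting on the cochains of $\G'$. This model has a natural operator $\sigma$ of degree $-1$ with $d\sigma+\sigma d=z-1$.

As $p\nmid t$, the element $z-1$ acts on $E_t$ as $p$ times a unit $\nu\in\Z_p^\times$. This has two consequences.
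\begin{itemize}
\item The group $H^*(\G;E_t)$ is killed by $p$. So it embeds in $H=H^*(\G;E_t/p)$ as the image of the Bockstein $\beta$.
\item On $H$ we have $\beta\sigma+\sigma\beta=\nu$.
\end{itemize}

Let $K_c\subseteq H$ be the kernel of reduction modulo $\m^c$. It is preserved by $\sigma$, by naturality. Proposition \ref{main prop} for $\ell=1$ shows that $H/K_{2n-1}$ and $H/K_{2n}$ have the same finite dimension, so $K_{2n-1}=K_{2n}$. The exact sequence
\[
0\to E_t/\big((p)+\m^{2n-1}\big)\xrightarrow{\ p\ }E_t/\big((p^2)+\m^{2n}\big)\to E_t/\big((p)+\m^{2n}\big)\to0
\]
shows that $\beta K_{2n}\subseteq K_{2n-1}$. So $\beta$ and $\sigma$ both act on $\Sh_1^{*,t}=H/K_{2n}$. It follows that $\Sh_1^{*,t}$ is $\beta$-acyclic and that $\Sh_0^{*,t}=\beta\Sh_1^{*,t}$. Parts (2) and (3) now follow from the case $\ell=1$, by applying the connecting map for multiplication by $p$.

Acyclicity also gives
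\[
\dim\Sh_1^{s,t}=\dim\Sh_0^{s,t}+\dim\Sh_0^{s+1,t}.
\]
On the other hand, no $h_{n,j}$ occurs in any differential, and $\zeta=\sum_jh_{n,j}$ is a cocycle of internal degree zero. Replacing the generator $h_{n,0}$ by $\zeta$ gives
\[\Lambda_n^{(1)}\cong\Lambda_n^{(0)}\otimes\Lambda(\zeta).\]
Let $f(x)$ be the Poincar\'e polynomial of $H^*(\Lambda_n^{(0)})$ in internal degree $t+|v_1|+\dots+|v_{n-1}|$. By the case $\ell=1$, that of $\Sh_1^{*,t}$ is $x^{n-1}(1+x)f(x)$. Dividing by $1+x^{-1}$, we find that the Poincar\'e polynomial of $\Sh_0^{*,t}$ is $x^nf(x)$. Since $|v_0|=0$, this is (1).
\end{proof}

\subsection{The action of $v_\ell$, and the classes that remain}

The subalgebra $L^{(\ell)}$ has codimension one in the nilpotent Lie algebra $L^{(\ell+1)}$, so it is normalized by $\xi_\ell$. Hence $\xi_\ell$ induces a derivation $\partial_\ell$ of $\Lambda_n^{(\ell)}$. Up to sign, $\partial_\ell$ is the coefficient of $h_{n-\ell,\ell}$ in the differential of $\Lambda_n^{(\ell+1)}$.

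\begin{prop}\label{v action}
Suppose that $t$ and $t+|v_\ell|$ are both generic. Under the isomorphisms of Proposition \ref{main prop}, multiplication by $v_\ell$ is a nonzero scalar multiple of $\partial_\ell$.
\end{prop}
\begin{proof}
Put $m'=m+p^\ell-1$. By Proposition \ref{linear} and \eqref{xi}, multiplication by $v_\ell$ sends $y_n^{-m}$ to a nonzero multiple of $\xi_\ell y_n^{-m'}$. On the induced modules in the proof of Lemma \ref{shapiro}, it is therefore a nonzero multiple of right multiplication by $\xi_\ell$. Under Shapiro's lemma, right multiplication by an element of the normalizer corresponds, up to sign, to its adjoint action. The passage to group cohomology is natural by Lemma \ref{comparison}(2).
\end{proof}

So the lengths of the $v_\ell$-towers in the shallow quotient are the sizes of the Jordan blocks of $\partial_\ell$ on $H^*(\Lambda_n^{(\ell)})$.

To say what lies outside the shallow quotient, write a monomial of $M$ as
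\[u^ay_n^{-m}=v_\ell^{a_\ell}\cdots v_{n-1}^{a_{n-1}}v_n^e,\qquad e=\frac{m-\sum a_i(p^i-1)}{p^n-1}\in\Z_{(p)} .\]
The \emph{exponent of $v_n$} in this monomial is $e$. It satisfies $e\equiv-(m+|a|)\pmod p$.

\begin{prop}\label{what remains}
Filter $E_t/I_\ell$ by giving $u_i$ filtration $n-i$. The input of the May spectral sequence for $H^*(\Sb;E_t/I_\ell)$ is the product of the groups $H^*(L;M)_\lambda$ with $\deg\lambda=t$.
\begin{enumerate}
\item The factors with $-\lambda_n<n$ add up to a copy of $k\otimes\Sh_\ell^{*,t}$.
\item In every other nonzero factor, each exponent of $v_n$ that occurs is congruent modulo $p$ to an integer of absolute value at most $2n-2$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{linear}, each $g_\nu$ acts on the $u_i$, and on a generator of $E_t/I_\ell$, as in the linear model, up to errors in $\m^p$. These errors have filtration at least $p>2n$, so they do not affect the leading term of $g_\nu-1$. Thus the associated graded $L$-module is $M$, and \eqref{may} has the stated input. Part (1) follows from Lemma \ref{shapiro} and Theorem \ref{thm A}(1).

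If $-\lambda_n\geq n$, then all cochains of weight $\lambda$ have positive depth. In positive depth, the \v Cech complex of the $M_J$ is a resolution of $M$. By Lemma \ref{cartan}, $H^*(L;M)_\lambda$ vanishes unless $m+a\equiv0\pmod p$ for some $a$ in the interval \eqref{window}. That interval has length $2n-2$, which gives (2).
\end{proof}

\section{Height shifting and growth}

\subsection{Deleting generators lowers the height}

\begin{proof}[Proof of Theorem \ref{thm B}]
Write $h_{i,j}$ as the interval of integers $[j,i+j]$, taken up to translation by $n$. The generators of $\Lambda_n$ are then the intervals of length between $1$ and $n$, and
\[d[a,b]=\sum_{a<c<b}[a,c][c,b].\]
The generators deleted in $\Lambda_n^{(0)}$ are the intervals whose right endpoint lies in $n\Z$. So in $\Lambda_n^{(0)}$ the sum runs only over $c\notin n\Z$.

Consider the intervals with both endpoints outside $n\Z$. Take the order-preserving bijection $\Z\smallsetminus n\Z\to\Z$ that fixes $1,\dots,n-1$. It turns translation by $n$ into translation by $n-1$, and intervals of length at most $n$ into intervals of length at most $n-1$. So these intervals generate a sub-DGA isomorphic to $\Lambda_{n-1}$.

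The remaining generators are $[0,b]$ for $1\leq b\leq n-1$, with
\[d[0,b]=\sum_{0<c<b}[0,c][c,b].\]
This is the Chevalley--Eilenberg differential of the standard module $U_{n-1}$, with $[0,b]$ corresponding to $y_b$. The differential preserves the number $i$ of these generators in a monomial. The summand with a given $i$ is the Chevalley--Eilenberg complex of $\bigwedge^iU_{n-1}$, shifted by $i$.
\end{proof}

\subsection{The size of the cohomology}

\begin{proof}[Proof of Theorem \ref{thm C}]
By Lemma \ref{comparison}(2) with trivial coefficients, $d_n=\dim H^*(\Lambda_n)$.

For the upper bound, the kernel of $L\to\mathfrak{n}$ has dimension $n(n+1)/2$, and $\mathfrak{n}$ acts nilpotently on its cohomology. Kostant's theorem, which holds for $p\geq n$ by \cite{FP}, gives $\dim H^*(\mathfrak{n};k)=n!$. By the Hochschild--Serre spectral sequence,
\[d_n\leq n!\,2^{n(n+1)/2}.\]
Since $\sqrt2<1.42$, this is at most $1.42^{n^2}$ for large $n$.

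For the lower bound, grade $\Lambda_n$ by the sum of the first subscripts. The differential preserves this grading, and there are $n$ generators in each of the degrees $1,\dots,n$. So the graded Euler characteristic of $H^*(\Lambda_n)$ is $\prod_{i=1}^n(1-z^i)^n$. It follows that
\[
d_n\ \geq\ \prod_{i=1}^n|1-z^i|^n\qquad\text{whenever }|z|=1.
\]
Take $z=\exp(3\pi\sqrt{-1}/2n)$. The function $\log(2\sin(x/2))$ is integrable and is monotone near its singularity at $0$. So the Riemann sums converge:
\[
\frac1n\sum_{i=1}^n\log|1-z^i|\longrightarrow\frac{2}{3\pi}\int_0^{3\pi/2}\log\big(2\sin(x/2)\big)\,dx=\frac{2\mathsf{G}}{3\pi}=0.1943\ldots,
\]
where $\mathsf{G}$ is Catalan's constant. Since $\log1.21<0.191$, we get $d_n\geq e^{0.194n^2}\geq1.21^{n^2}$ for large $n$, uniformly in $p$.

By Theorem \ref{thm B}, $H^*(\Lambda_n^{(0)})$ has a subspace of dimension $d_{n-1}$. It is spread over at most $n^2$ cohomological degrees and at most $(2n)^n$ weights. So some bidegree of $H^*(\Lambda_n^{(0)})$ has dimension at least
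\[\frac{d_{n-1}}{n^2(2n)^n},\]
and this exceeds $1.21^{n^2}$ for large $n$.

As $t$ runs through $p$ consecutive members of a residue class modulo $2(p^n-1)$, the number $t/2$ runs through all residues modulo $p$. So the class that corresponds to this bidegree contains a generic $t$ with $n^2<t<2p^{n+1}$. Theorem \ref{thm A} and \eqref{descent} complete the proof.
\end{proof}

\begin{corollary}
There is no polynomial $f$ such that $\dim_{\F_p}(\pi_iL_{K(n)}S^0)/p\leq f(i)$ for all $i>0$, all $n$, and all $p>3n^3$.
\end{corollary}
\begin{proof}
Choose $p$ between $3n^3$ and $6n^3$. The stem $i$ in Theorem \ref{thm C} then satisfies $\log i=O(n\log n)$, while the dimension is at least $1.21^{n^2}$.
\end{proof}

\begin{remark}
The best choice of $z$ replaces $1.21$ by Sudler's constant $1.2197\ldots$ \cite{Su}. We do not know whether $d_n^{1/n^2}$ converges to that constant.
\end{remark}

\subsection{Examples at heights $2$ and $3$}

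\begin{example}
\textbf{Height 2.} The DGA $\Lambda_2^{(0)}$ is exterior on $h_{1,0}$ and $h_{2,1}$, with zero differential. So each generic $\beta_a$ belongs to a family of four classes, in filtrations $2,3,3,4$.

One step earlier, $\Lambda_2^{(1)}$ is exterior on $h_{1,0}$, $h_{2,0}$ and $\zeta$, again with zero differential. We have $\partial_1h_{2,0}=\pm h_{1,0}$. Apart from the factor $\Lambda(\zeta)$, there are three Jordan blocks, of sizes $1,2,1$. These are the lengths of the generic $v_1$-Bockstein differentials in the known calculation \cite{SY,Be}.
\end{example}

\begin{example}
\textbf{Height 3.} Deleting $h_{3,0}$, $h_{2,1}$ and $h_{1,2}$ leaves six generators. Four of them can be taken to be the cocycles $h_{1,0}$, $h_{1,1}$, $h_{2,2}$ and $h_{3,1}+h_{3,2}$. The other two satisfy
\[dh_{2,0}=h_{1,0}h_{1,1},\qquad dh_{3,1}=h_{1,1}h_{2,2}.\]
Apart from the exterior factor on $h_{3,1}+h_{3,2}$, this complex calculates the cohomology of a one-dimensional Lie algebra, dual to $h_{1,1}$. The coefficients are the exterior algebra on a sum of two Jordan blocks of size $2$. The exterior powers of that sum have $1,2,4,2,1$ Jordan blocks.

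So for $p>81$, each generic $\gamma_a$ belongs to a family of $40$ classes in $\pi_*L_{K(3)}S^0$. Graded by Adams--Novikov filtration, the family has Poincar\'e polynomial
\[
x^3(1+x)^2(1+2x+4x^2+2x^3+x^4).
\]
In the decomposition of Theorem \ref{thm B}, the three summands have dimensions $12$, $16$ and $12$.
\end{example}

\end{document}
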